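\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Symplectic automorphisms of $T^*S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cS_n$ be the group of symplectic automorphisms of the unit cotangent disc
bundle of $S^n$ with support in the interior. Seidel \cite{seidel} showed that
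$\cS_2$ has the weak homotopy type of $\Z$, generated by the Dehn twist, and
raised the corresponding problem in higher dimensions. For certain $n$,
Dimitroglou Rizell and Evans \cite{dre} found further homotopy classes, detected
by exotic spheres which do not bound parallelizable manifolds. We prove that for
every $n \geq 5$, infinitely many homotopy groups of $\cS_n$ contain elements of
infinite order which become trivial in the diffeomorphism group. For
$n = 6,10,14,\dots$ we show that the Dehn twists obtained by reparametrizing the
zero-section are in bijection with the homotopy $(n+1)$-spheres. The main step is
a signature computation with generating functions. It also shows that no exotic
sphere has a Lagrangian embedding into $T^*S^{4k-1}$.
\end{abstract}
\maketitle

Write $T_n$ for the unit disc bundle in $T^*S^n$. The diffeomorphisms of $T_n$
with support in the interior form a group $\cD_n$, which we give the
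$C^\infty$-topology, and the symplectic ones form a subgroup $\cS_n$. Seidel's
theorem \cite{seidel} has two parts: the higher homotopy groups of $\cS_2$ vanish,
and $\pi_0(\cS_2)$ is freely generated by the Dehn twist $\tau$. We ask for which
$n$ these statements remain true.

\begin{theorem} \label{th:higher}
Let $n \geq 5$, $k > n/2$ and $i = 4k-n-2$. The kernel of
$\pi_i(\cS_n) \to \pi_i(\cD_n)$ contains an element of infinite order.
\end{theorem}

Combined with Seidel's theorem and the classical case of the annulus, this gives:

\begin{corollary}
For $n \neq 3,4$, the group $\cS_n$ is weakly homotopy equivalent to a discrete
group if and only if $n \leq 2$. For $n \geq 5$ its rational homotopy is
infinite-dimensional.
\end{corollary}

Rescaling the fibres shows that $\cS_n$ and $\cD_n$ are weakly equivalent to the
corresponding groups of compactly supported maps of $T^*S^n$, and we will use
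these interchangeably. A diffeomorphism $\phi$ of $S^n$, with cotangent lift
$\hat\phi$, gives a reparametrized twist $\tau_\phi = \hat\phi\tau\hat\phi^{-1}$.
For $n \geq 5$ the group $\pi_0(\Diff^+(S^n))$ is the group $\Theta_{n+1}$ of
homotopy spheres. The question left open at the end of \cite{seidel} is whether
it fixes $[\tau]$.

\begin{theorem} \label{th:components}
Let $n \geq 5$. If $n \equiv 2 \pmod 4$, the map $\Theta_{n+1} \to \pi_0(\cS_n)$,
$[\phi] \mapsto [\tau_\phi]$, is injective. For all $n \geq 5$, the stabilizer of
$[\tau]$ in $\Theta_{n+1}$ is annihilated by $2$.
\end{theorem}

For instance, the zero-section of $T^*S^6$ carries $28$ Dehn twists, no two of
which are symplectically isotopic. By Lemma \ref{th:smooth} below, all of them
are smoothly isotopic.

Families of the form $\tau_\phi$ were studied by Dimitroglou Rizell and Evans
\cite{dre}, who gave the first examples with $[\tau_\phi] \neq [\tau]$ and with
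nontrivial higher homotopy. The idea of turning a null-homotopy of such a family
into a Lagrangian homotopy sphere is theirs. Their obstruction comes from
Abouzaid's work \cite{abouzaid} and lies in the finite group $\Theta_m/bP_{m+1}$,
where $bP_{m+1}$ consists of the boundaries of parallelizable manifolds. It
therefore cannot establish infinite order, and it does not see Milnor's spheres.
We need an obstruction with values in $\Q$.

By a framing of a manifold we mean a stable trivialization of its tangent bundle.
Standard spheres always carry the framing which extends over the disc. If $L$ is a
closed framed $(4k-1)$-manifold, then for some $r>0$ the union of $r$ copies of
$L$ bounds a compact framed manifold $B$. The \emph{defect} of $L$ is
$\sign(B)/r$. It is well-defined because closed framed manifolds have signature
zero. A Lagrangian embedding $L \subset T^*S^m$ identifies $TL \otimes \C$ with
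the pullback of $TS^m \otimes \C$, and so trivializes it stably. We call a framing
of $L$ \emph{compatible} if its complexification is homotopic to this
trivialization.

\begin{theorem} \label{th:lagrangian}
Let $L \subset T^*S^m$ be a Lagrangian homotopy sphere, $m \geq 5$.

{\rm (a)} If $m = 4k-1$, then $L$ is diffeomorphic to $S^m$, and every compatible
framing of $L$ has defect zero.

{\rm (b)} For any $m$, the class of $L$ in $\Theta_m$ has order at most two.
\end{theorem}

Every closed exact Lagrangian submanifold of $T^*S^m$ is a homotopy sphere
\cite{kragh}, so this applies to all of them. For odd $m \geq 5$ it is known that
\begin{equation} \label{eq:bp}
L \in bP_{m+1}.
\end{equation}
This is due to Abouzaid \cite{abouzaid} for $m \equiv 1 \pmod 4$ and to Ekholm,
Kragh and Smith \cite{eks} in general, and we will use it. For even $m$, part (b)
follows from the theorem of Abouzaid, \'Alvarez-Gavela, Courte and Kragh
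\cite{aack} that the normal invariant of a nearby Lagrangian is $2$-torsion; we
include a short argument for the case at hand. The new part is (a). We first
deduce Theorems \ref{th:higher} and \ref{th:components}, and prove Theorem
\ref{th:lagrangian} afterwards.

We use the following model for $\tau$. Take a smooth function $\theta$ on
$[0,\infty)$ with $\theta(s) = \pi - s$ near $0$, $\theta'<0$ on $[0,\frac12)$ and
$\theta = 0$ on $[\frac12,\infty)$. Then $\tau$ moves a covector $p \neq 0$ by the
unit speed geodesic flow for time $\theta(|p|)$, and is the antipodal map on the
zero-section. Fix $x_0 \in S^n$, let $F = \R^n$ be the cotangent fibre at $x_0$,
and let $F^\circ \subset F$ be the open ball of radius $\frac12$. The restriction
of $\tau$, followed by projection to the base, is a diffeomorphism
$F^\circ \to S^n \setminus \{x_0\}$. We use it to identify these two manifolds.
Then $\tau|F^\circ$ is a section $q \mapsto (q,dg_q)$ for some function $g$, and
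$\tau$ is the identity on $F \setminus F^\circ$.

A \emph{family} $\phi = (\phi_y)_{y \in \R^i}$, $i \geq 0$, will mean a smooth
family of diffeomorphisms supported inside a closed ball $D \subset F^\circ$, with
$\phi_y = \id$ for $|y| \geq 1$. It acts on both $F$ and $S^n$. The maps
$\tau_{\phi_y}$ define a class $[\tau_\phi] \in \pi_i(\cS_n,\tau)$, and for $i>0$
this gives a homomorphism $\pi_i(\Diff_\partial(D)) \to \pi_i(\cS_n,\tau)$.

Set $m = n+i+1$. Let $\Sigma(\phi)$ be the one-point compactification of
$F \times \R^i \times \R$, smoothed at infinity as follows. Outside
$D \times \{|y| \leq 2\} \times [0,2]$ we identify it with
$S^m = \R^m \cup \{\infty\}$ by the chart
\begin{equation} \label{eq:chart}
(q,y,t) \longmapsto
\begin{cases}
(\phi_y(q),y,t) & t > 2,\\
(q,y,t) & t \leq 2.
\end{cases}
\end{equation}
This is a homotopy sphere, and for $i = 0$ it is the usual one associated to
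$\phi$. A \emph{vertical framing} is an unstable trivialization of the tangent
bundle along the fibres $F \times \{(y,t)\}$ which, outside a compact set, is
standard in the chart \eqref{eq:chart}. Add to it lifts of the coordinate vector
fields of $\R^{i+1}$, also standard near infinity. The result determines a framing
of $\Sigma(\phi)$ which agrees with that of $S^m$ near $\infty$.

\begin{lemma} \label{th:suspension}
Let $n \geq 2$. If $[\tau_\phi]$ is the class of the constant family $\tau$, then
$\Sigma(\phi)$ has a Lagrangian embedding into $T^*S^m$. If moreover
$m \geq 2n$, then any vertical framing gives a compatible framing.
\end{lemma}

\begin{proof}
Choose a smooth family $\psi_{y,t}$ of symplectic automorphisms, supported in a
fixed compact set, which equals $\tau$ if $t \leq 0$ or $|y| \geq 2$ and equals
$\tau_{\phi_y}$ for $t$ near $1$. For $t \leq 1$ put
$j_{y,t} = \tau^{-1}\psi_{y,t}|F$. As $\hat\phi_y$ fixes $F$ pointwise,
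$\psi_{y,1}|F^\circ$ is the case $s = 0$ of
\[
q \longmapsto \bigl(\phi_y(q),\;
d\bigl((1-s)\, g \circ \phi_y^{-1} + s g\bigr)_{\phi_y(q)}\bigr).
\]
These are Lagrangian embeddings, independent of $s$ outside $D$, and for $s = 1$
we get $\tau|F^\circ$ precomposed with $\phi_y$. Use them, composed with
$\tau^{-1}$, to continue $j_{y,t}$ over $1 \leq t \leq 2$. We obtain Lagrangian
embeddings $j_z: F \to T^*S^n$, depending smoothly on $z = (y,t) \in \R^{i+1}$,
with $j_z = \phi_y : F \to F$ for $t \geq 2$. They agree with the inclusion
outside a compact subset of $F$, and everywhere if $t \leq 0$ or $|y| \geq 2$.

The canonical one-form $\lambda$ vanishes on $F$. Since $H^1_c(F) = 0$, we have
$j_z^*\lambda = dS_z$ for a unique compactly supported function $S_z$. On
$F \times \R^{i+1}$ this means that $j^*\lambda = dS + h \cdot dz$ for some
function $h$ with values in $\R^{i+1}$. Both $S$ and $h$ have compact support. The
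suspension
\[
\tilde\jmath(q,z) = (j_z(q),z,-h(q,z)) \in T^*S^n \times T^*\R^{i+1}
\]
is a Lagrangian embedding. Outside a compact set it is the chart
\eqref{eq:chart} followed by the inclusion of $F \times \R^{i+1}$.

Rotate the last factor $T^*\R$ by a right angle, so that the $t$-axis becomes a
cotangent fibre, and identify $S^n \times \R$ with $\R^{n+1} \setminus \{0\}$ by
$(x,r) \mapsto e^r x$. This embeds $T^*S^n \times T^*\R$ symplectically into
$T^*\R^{n+1}$, and takes $F \times \R$ linearly onto the fibre at $x_0$. Taking
the product with $T^*\R^i$ and applying an affine symplectic map, we get a
symplectic embedding
\[
\kappa: T^*S^n \times T^*\R^{i+1} \longrightarrow T^*\R^m \subset T^*S^m
\]
which maps $F \times \R^{i+1} = \R^m$ identically onto the zero-section. Hence
$\kappa \circ \tilde\jmath$ extends to a Lagrangian embedding of $\Sigma(\phi)$.

Now take a vertical framing. A Lagrangian frame is a basis of a Lagrangian
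subspace, and the space of such frames in $\R^{2m}$ retracts onto $U(m)$. The
derivative of $\kappa \circ \tilde\jmath$ turns our frames on
$\Sigma(\phi) \setminus \{\infty\}$ into Lagrangian frames which are constant near
infinity. The resulting class in $\pi_m(U)$ is the obstruction to compatibility.

Under $d\tilde\jmath$ the vertical vectors have the form $(a,0,b)$, and the lifts
have the form $(a',\partial_{z_l},b')$. Replace them by $(a,0,sb)$ and
$(sa',\partial_{z_l},s^2b')$, and let $s$ go from $1$ to $0$. This is a homotopy
of Lagrangian frames, constant near infinity. It ends at a Lagrangian frame of
$T^*S^n$ together with the constant frame of $\R^{i+1}$. Therefore the obstruction
is in the image of a homomorphism $\pi_m(\mathcal{F}) \to \pi_m(U)$, where
$\mathcal{F}$ is the space of Lagrangian frames of $T^*S^n$; the standard frames
along $F$ form a contractible subspace, which serves as base point. Up to
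homotopy, $\mathcal{F}$ is a $U(n)$-bundle over $S^n$, so $\pi_m(\mathcal{F})$ is
finite for $m \geq 2n$. Since $\pi_m(U)$ is torsion-free, the obstruction
vanishes.
\end{proof}

\begin{lemma} \label{th:smooth}
If $i>0$ and $\pi_{n+i}(O(n))$ is finite, the image of $[\tau_\phi]$ in
$\pi_i(\cD_n,\tau)$ has finite order. If $i = 0$ and $\pi_n(O(n)) = 0$, which is
the case for $n = 6$, then $\tau_\phi$ is isotopic to $\tau$ in $\cD_n$.
\end{lemma}

\begin{proof}
Any smooth embedding $e: T_n \to T^*S^n$ defines a compactly supported
diffeomorphism $e\tau e^{-1}$. So it is enough to contract the family of
embeddings $\hat\phi_y|T_n$, or a multiple of it.

Write $T^*F^\circ = F^\circ \times \R^n$, and choose a compactly supported map
$b: F^\circ \to \R^n$ with $b(q) = q$ on $D$. For $0 \leq s \leq 1$ the maps
\[
(\phi_y(q),\, s\, b(q)), \qquad
((1-s)\phi_y(q) + sq,\, b(q)), \qquad
(q,\, (1-s)\, b(q))
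\]
are embeddings. For the middle one, note that the first coordinate maps $D$ to
itself and is the identity outside $D$, while the second is the identity on $D$.
Performed in succession, they contract the restriction of $\hat\phi_y$ to the
zero-section. For $\phi_y = \id$ they trace out a path and its reverse, so the
contraction can be made based.

By isotopy extension and the uniqueness of tubular neighbourhoods, the family
$\hat\phi_y|T_n$ is homotopic to a family of linear automorphisms of the bundle
$T^*S^n$ which are trivial near $x_0$. Such families are classified by
$\pi_{n+i}(O(n))$.
\end{proof}

The families needed for Theorem \ref{th:higher} come from Weiss' discovery
\cite{weiss} that the Pontryagin class $p_k$ of a topological $\R^n$-bundle can be
nonzero for $k>n/2$. We use it in the form proved by Krannich and Kupers
\cite{kk}: for all $d \geq 6$ and $k \geq 1$, there is a bundle over $S^{4k}$ with
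structure group $\Homeo(D^d)$ whose underlying $\R^d$-bundle has nonzero rational
class $p_k$.

\begin{lemma} \label{th:weiss}
Let $n \geq 5$ and $i = 4k-n-2 > 0$. There is a class in
$\pi_i(\Diff_\partial(D))$ each of whose nonzero multiples is represented by a
family $\phi$ with a vertical framing of nonzero defect.
\end{lemma}

\begin{proof}
Start with the bundle just mentioned for $d = 6$. Coning gives an equivalence
$\Homeo(S^5) \simeq \Homeo(D^6)$, and there is a fibration
$\Top(5) \to \Homeo(S^5) \to S^5$. Here $m = 4k-1$ is at least $7$, so
$\pi_m(S^5)$ is finite. Hence a multiple of our bundle comes from an
$\R^5$-bundle, and its underlying $\R^6$-bundle is the sum of that with a trivial
line. By stabilizing we obtain $\beta \in \pi_m(\Top(n))$ whose associated bundle
over $S^{4k}$ has $p_k \neq 0$. Its Hirzebruch number $L_k(\beta)$ is then also
nonzero.

Given a family $\phi$, the Alexander trick extends \eqref{eq:chart} to a
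fibre-preserving homeomorphism, and hence identifies $\Sigma(\phi)$ with $S^m$.
Comparing a vertical framing with the standard one by means of this homeomorphism
gives an element of $\pi_m(\Top(n))$. Morlet's theorem
\cite{bl}, \cite[Essay V]{ks} says that for $n \geq 5$ every element arises in
this way, and that $[\phi]$ is its image under
\[
\pi_m(\Top(n)) \longrightarrow \pi_m(\Top(n)/O(n)) \cong \pi_i(\Diff_\partial(D)).
\]
Realize $l\beta$ in this way, where $l \neq 0$, and let $B$ be a framed manifold
bounded by $r$ copies of $\Sigma(\phi)$. Coning off the boundary components gives
a closed topological manifold. Its stable tangent bundle is trivial over $B$, and
is clutched by $\pm l\beta$ over each cone, with the same sign each time. By the
signature theorem for topological manifolds, $\sign(B) = \pm r\, l\, L_k(\beta)$,
which is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:higher}]
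We have $i>0$ and $m = 4k-1 > 2n$. Take the class given by Lemma \ref{th:weiss},
and suppose that a nonzero multiple $[\phi]$ of it has $[\tau_\phi] = 0$. By Lemma
\ref{th:suspension}, $\Sigma(\phi)$ is a Lagrangian submanifold of $T^*S^m$ with a
compatible framing of nonzero defect. This contradicts Theorem
\ref{th:lagrangian}(a). Thus we have an element of infinite order in
$\pi_i(\cS_n)$. Since $n+i$ is even, $\pi_{n+i}(O(n))$ is finite, and by Lemma
\ref{th:smooth} a nonzero multiple of this element dies in $\pi_i(\cD_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:components}]
The map $[\phi] \mapsto [\tau_\phi]$ is an orbit map for the action of
$\Theta_{n+1}$, so only the stabilizer matters. Represent an element of the
stabilizer by a diffeomorphism $\phi$ supported in $D$. Lemma \ref{th:suspension}
with $i = 0$ embeds $\Sigma(\phi)$ into $T^*S^{n+1}$ as a Lagrangian submanifold.
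Now apply Theorem \ref{th:lagrangian}.
\end{proof}

We turn to Theorem \ref{th:lagrangian}. Consider smooth functions $f$ on
$\R \times \R^{d-1}$ which equal the first coordinate outside a compact set and
have $0$ as a regular value. Such an $f$ is a \emph{tube function} if it can be
deformed, within this class, to a standard one. For a standard one, $\{f \leq 0\}$
is a half-space with one trivially attached handle, and contains exactly one
critical point, which is nondegenerate.

Let $f(x,v)$ be a smooth family of tube functions, with $x$ in a compact manifold
$P$. Its \emph{critical set} is $\{\partial_v f = 0,\ f<0\}$. The family
\emph{generates} $L \subset T^*P$ if this set is cut out transversely and
$(x,v) \mapsto (x,\partial_x f)$ maps it diffeomorphically onto $L$. We need two
known results.

(G1) Every closed exact Lagrangian submanifold of $T^*S^m$ is generated by a
family of tube functions. This is proved by Abouzaid, Courte, Guillermou and Kragh
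\cite{acgk}. (They allow an extra summand independent of the first coordinate,
which is removed by translating that coordinate.)

(G2) Tube functions can be stabilized by nondegenerate quadratic forms in new
variables, without changing the Lagrangian which they generate. The stable space
of tube functions is Waldhausen's tube space $\cT$, see \cite{acgk}. By
\cite{waldhausen} there is a fibration $\mathcal{H} \to \cT \to BG$, where
$\mathcal{H}$ is the stable $h$-cobordism space of a point and $BG$ classifies
stable spherical fibrations. It gives
$\pi_j(\cT) \otimes \Q \cong K_{j+1}(\Z) \otimes \Q$ for $j>1$. By Borel's
computation \cite{borel}, $\pi_{4k-1}(\cT)$ is therefore a torsion group.

It is convenient to change coordinates. Each $f_x$ extends to $\R \times S^{d-1}$,
which we identify with $\R^d \setminus \{0\}$ in such a way that $f = \log|v|$
near $0$ and near infinity. From now on $v$ denotes this new coordinate. The set
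\[
Y = \{f \leq 0\} \cup (P \times \{0\}) \subset P \times \R^d
\]
is a smooth bundle of compact $d$-manifolds over $P$, each homotopy equivalent to
a sphere. If the critical set $B$ is cut out transversely, the derivative of
$\partial_v f$ trivializes its normal bundle, so that
\begin{equation} \label{eq:framing}
TB \oplus \R^d \cong TP \oplus \R^d.
\end{equation}
Thus a framing of $P$ induces one of $B$.

\begin{lemma} \label{th:framing}
Suppose that $f$ generates $L \subset T^*S^m$, $m \geq 2$. The framing
\eqref{eq:framing} of $L$ is compatible. Its bordism class $[L] \in \pi_m^s$
satisfies $2[L] = 0$, and maps to zero in $K_m(\Z)$.
\end{lemma}

\begin{proof}
Let $V$ be the restriction of $TS^m \oplus \R^d$ to the critical set, $\Pi$ the
projection to its first summand, and $H$ the covariant Hessian of $f$. Consider
the endomorphism $\Pi + \sqrt{-1}\,H$ of $V \otimes \C$. Split its domain as
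$(TL \oplus \R^d) \otimes \C$ by \eqref{eq:framing}. It is then block triangular.
One diagonal block is the isomorphism $TL \otimes \C \to TS^m \otimes \C$ given by
the Lagrangian embedding, and the other is multiplication by $\sqrt{-1}$. In
particular it is invertible. A complex symmetric matrix with positive definite
real part is also invertible, so we can deform first $\Pi$ linearly to the
identity and then $H$ to zero, staying among automorphisms. This proves
compatibility.

Let $\chi(Y) \in \pi^0_s(S^m) = \Z \oplus \pi_m^s$ be the Becker--Gottlieb
transfer of $1$. It is represented by the zero set of any generic vertical vector
field pointing outwards along $\partial Y$, framed by the derivative of that field
\cite{bg,bm}. We use the fibrewise gradient of $f$, rescaled near $0$ so that it
equals $v$. Its zero set is the union of $S^m \times \{0\}$ and $L$. Hence
\[
\chi(Y) - 1 = \pm 1 + [L].
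\]

The index theorem of Dwyer, Weiss and Williams \cite{dww} states that, for a
smooth bundle of compact manifolds with free fibre homology, the image of the
transfer of $1$ under $QS^0 \to K(\Z)$ is the alternating sum of the classes of
the homology local systems. Over $S^m$ these local systems are constant, so $[L]$
maps to zero in $K_m(\Z)$.

The class $\chi(Y)$ is also the trace of the identity on the fibrewise suspension
spectrum of $Y$ \cite{bg}. The section $S^m \times \{0\}$ splits that spectrum
into the unit and an invertible fibrewise spectrum $X$. The trace of the identity
is additive, multiplicative and unchanged by duality. So $\chi(Y)-1 = \chi(X)$,
and $\chi(X)^2 = \chi(X)\chi(X^{-1}) = 1$. Products of reduced classes on $S^m$
vanish, and it follows that $2[L] = 0$.
\end{proof}

The next lemma is the central one. Its proof comes last.

\begin{lemma} \label{th:signature}
Let $k \geq 2$, and let $P$ be the complement in $S^{4k}$ of the interiors of
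finitely many disjoint closed balls. Let $f$ be a family of tube functions over
$P$ whose restriction to each boundary component generates an embedded Lagrangian
homotopy sphere. After a small perturbation of $f$ relative to $\partial P$, the
critical set $B$ is a compact framed manifold with $\sign(B) = 0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:lagrangian}]
(a) Generate $L$ by a family $f$, as in (G1). By (G2) we may assume, after
stabilizing, that the homotopy class of $f$ has finite order $r$. Let $P$ be
$S^{4k}$ with $r$ balls removed. The family which equals $f$ on each boundary
sphere extends over $P$, and the extension can be taken smooth. Lemma
\ref{th:signature} gives a framed manifold of signature zero whose boundary
consists of $r$ copies of $L$, each with the framing \eqref{eq:framing}. So that
framing has defect zero.

By Lemma \ref{th:framing} it is compatible. Since $\pi_{4k-1}(O) \to
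\pi_{4k-1}(U)$ is injective, a compatible framing of $L$ is unique up to homotopy
and reversal of orientation. This proves the statement about defects.

By \eqref{eq:bp}, the class $[L] \in \pi^s_{4k-1}$ lies in the image of the
$J$-homomorphism. Quillen \cite{quillen} proved that this image injects into
$K_{4k-1}(\Z)$. Lemma \ref{th:framing} therefore gives $[L] = 0$, so that $L$
itself bounds a framed manifold. The signature of that manifold is the defect,
which is zero. By Kervaire and Milnor \cite[\S 7]{km}, $L$ is diffeomorphic to
$S^m$.

(b) For $m \equiv 3 \pmod 4$ use (a). For $m \equiv 1 \pmod 4$ use \eqref{eq:bp}
and the fact that $bP_{m+1}$ has order at most two. For even $m$ the group
$\Theta_m$ injects into the cokernel of $J$, and $2[L] = 0$ by Lemma
\ref{th:framing}. Both facts about homotopy spheres are in \cite{km}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{th:signature}]
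We will find a subspace of $H^{2k}(B;\Q)$ which is its own orthogonal complement.
The method is a relative form of the duality for Legendrian submanifolds of
Ekholm, Etnyre and Sabloff \cite{ees}, in the generating function version of
Bourgeois, Sabloff and Traynor \cite{bst}. All cohomology has rational
coefficients.

Put $U = \{f<0\} \subset P \times (\R^d \setminus \{0\})$. Perturb $f$ so that
$\partial_v f$ is transverse to zero on $U$, and so that no two distinct points
$(x,v)$, $(x,v')$ of $B$ have the same values of both $f$ and $\partial_x f$. Both
conditions hold over $\partial P$ by assumption. In the interior they hold
generically by multijet transversality, since the second one excludes the
solutions of $4k+2d+1$ equations in $4k+2d$ unknowns. Then $B$ is a compact framed
$4k$-manifold, and $\partial B$ is a union of homotopy spheres.

Compose $f|U$ with an increasing diffeomorphism $(-\infty,0) \to \R$ which is the
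identity near $f(B)$, and keep the name $f$ for the result. It is a proper
function on $U$. Outside a compact set $(x,f): U \to P \times \R$ is a submersion,
so the ends of $U$ are cylinders on level sets of $f$, compatibly with the
projection to $P$. Give $U$ a metric which is a product on these ends. Define
\[
E = U \times_P U, \qquad
\delta(x,v,v') = f(x,v) - f(x,v'), \qquad
\iota(x,v,v') = (x,v',v).
\]
The manifold $E$ is oriented, of dimension $4k+2d$, and $\partial E$ is the part
lying over $\partial P$. We have $\delta \circ \iota = -\delta$. The fibrewise
gradient $Z$ of $\delta$ is bounded, hence complete. It is tangent to
$\partial E$, and $d\delta(Z) \geq 1$ outside a compact set. After changing $Z$ on
a compact set we can use it for Morse theory with $\delta$ and
$\delta|\partial E$.

The critical points of $\delta$ on the diagonal $v = v'$ form a copy of $B$, which
is fixed pointwise by $\iota$. The functions
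$\xi = \partial_v f(x,\frac12(v+v'))$ and $\eta = v-v'$ are normal coordinates
along it, and
\begin{equation} \label{eq:hessian}
\delta = \langle \xi,\eta \rangle + O(|\eta|^3).
\end{equation}
So $B$ is a Morse--Bott critical manifold of index $d$. The same holds for
$\partial B \subset \partial E$. By our perturbation, $\delta$ has no other
critical points at level $0$. The critical locus is compact, so for some $\eps>0$
there are no others in $\delta^{-1}[-\eps,\eps]$. A critical point of
$\delta|\partial E$ off the diagonal would be a double point of one of the
boundary Lagrangians. Hence
\begin{equation} \label{eq:embedded}
\text{$\partial B$ is the entire critical locus of $\delta|\partial E$.}
\end{equation}

For regular values $a<b$, write $E_a = \delta^{-1}(a)$ and
$E_{a,b} = \delta^{-1}[a,b]$, and set
\begin{align*}
H^j(a,b) &= H^{j+d}(E_{a,b},\, E_a),\\
H^j_\partial(a,b) &= H^{j+d}(E_{a,b},\, E_a \cup (E_{a,b} \cap \partial E)).
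\end{align*}
Lowering $b$ gives restriction maps between these groups, and lowering $a$ gives
extensions by zero. We need four facts.

(i) \emph{The pairing $H^j(a,b) \times H^{4k-j}_\partial(-b,-a) \to \Q$ given by
$\int \alpha \cup \iota^*\beta$ is defined and perfect.} Take a large compact
subset of $E_{a,b}$, and add to it all segments of $Z$-trajectories in $E_{a,b}$
which meet it. Since $d\delta(Z) \geq 1$ outside the original subset, the result
is still compact. Its complement is the product of an open subset of $E_a$ with
$[a,b]$, compatibly with $\partial E$. Both pairs of spaces are acyclic on these
complements, so their cohomology agrees with their compactly supported cohomology.
Now $\iota$ takes $(E_{a,b},E_b)$ to $(E_{-b,-a},E_{-b})$, and the assertion is
Poincar\'e--Lefschetz duality for $E_{a,b}$.

(ii) \emph{We have $H^j(-\eps,\eps) \cong H^j(B)$ and
$H^j_\partial(-\eps,\eps) \cong H^j(B,\partial B)$, and the pairing between them
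is the intersection pairing of $B$, up to an overall sign.} By \eqref{eq:hessian},
the negative normal bundle of $B$ is the trivial bundle $\{\eta = -\xi\}$. The two
isomorphisms are given by its Thom class $u$. The involution $\iota$ takes this
bundle to the positive normal bundle $\{\eta = \xi\}$. Hence $u \cup \iota^*u$ is
the Thom class of the whole normal bundle, oriented by $(\xi,\eta)$ up to a sign
depending only on $d$. The resulting orientation of $B$ is that of the framing
\eqref{eq:framing}, up to a sign which is the same on all components.

(iii) \emph{For $a<0$, the map $H^{2k}_\partial(a,\eps) \to H^{2k}(a,\eps)$ is an
isomorphism.} By \eqref{eq:embedded}, the third term in the long exact sequence
containing this map is $H^*(\partial B)$. That vanishes in degrees $2k-1$ and
$2k$. For the same reason the intersection pairing is a nondegenerate form on
$H^{2k}(B)$.

(iv) \emph{For large $c$, $H^{2k}(-c,c) = 0$.} Vector fields on $P$ have bounded
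lifts to $E$ along which the derivative of $\delta$ is bounded. For large $c$ we
can make these lifts tangent to $E_{\pm c}$ by adding bounded multiples of $Z$. So
$(E_{-c,c},E_{-c})$ is a locally trivial bundle of pairs over $P$. The same
argument applies over an interval, to a path from $f_x$ to a standard tube
function. For a standard tube function, the difference function has a single
critical point, nondegenerate of index $d$. The cohomology of the fibre pair is
therefore $\Q$, in degree $d$. As $P$ is simply connected, we get
$H^{2k}(-c,c) \cong H^{2k}(P) = 0$.

Now consider the restriction and extension maps
\[
H^{2k}(-\eps,c) \stackrel{\rho}{\longrightarrow}
H^{2k}(-\eps,\eps) \stackrel{e}{\longrightarrow} H^{2k}(-c,\eps).
\]
The composite factors through $H^{2k}(-c,c)$, so it is zero by (iv). The
coboundary $H^{2k}(-\eps,\eps) \to H^{2k+1}(\eps,c)$ has kernel $\im(\rho)$ and
factors through $e$. Together these give $\im(\rho) = \ker(e)$.

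Under the pairings (i), the transpose of $\rho$ is the extension map
$H^{2k}_\partial(-\eps,\eps) \to H^{2k}_\partial(-c,\eps)$, which by (iii) is
identified with $e$. In view of (ii), this means that $\ker(e)$ is the orthogonal
complement of $\im(\rho)$ for the intersection form on $H^{2k}(B)$. Hence
$\im(\rho)$ is its own orthogonal complement, and $\sign(B) = 0$.
\end{proof}

\begin{remark}
Two things are left open. The first is whether Seidel's theorem holds for $n = 3$
and $n = 4$. For $n = 3$ reparametrization gives nothing, because
$\Diff_\partial(D^3)$ is contractible by Hatcher's theorem. For $n = 4$ our proof
would apply to any vertically framed family of diffeomorphisms of $D^4$ with
$k \geq 3$ and nonzero defect, but we do not know whether one exists.

The second is the $2$-torsion allowed by Theorem \ref{th:components} when
$n \not\equiv 2 \pmod 4$. For $n \equiv 0 \pmod 4$, by \eqref{eq:bp}, only the
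Kervaire sphere is in question. Our argument passes to a multiple of the class of
$f$ in $\pi_m(\cT)$, and so gives no information about the Kervaire invariant.
\end{remark}

\begin{thebibliography}{99}

\bibitem{abouzaid}
M.~Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres},
Ann. of Math. \textbf{175} (2012).

\bibitem{aack}
M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte and T.~Kragh, \emph{The normal
invariant of a nearby Lagrangian}, preprint, 2025.

\bibitem{acgk}
M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating
functions and the nearby Lagrangian conjecture}, Duke Math. J. \textbf{174}
(2025).

\bibitem{bg}
J.~C. Becker and D.~H. Gottlieb, \emph{Transfer maps for fibrations and duality},
Compositio Math. \textbf{33} (1976).

\bibitem{borel}
A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{7} (1974).

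\bibitem{bst}
F.~Bourgeois, J.~Sabloff and L.~Traynor, \emph{Lagrangian cobordisms via
generating families: construction and geography}, Algebr. Geom. Topol.
\textbf{15} (2015).

\bibitem{bm}
G.~Brumfiel and I.~Madsen, \emph{Evaluation of the transfer and the universal
surgery classes}, Invent. Math. \textbf{32} (1976).

\bibitem{bl}
D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of
diffeomorphisms I}, Trans. Amer. Math. Soc. \textbf{196} (1974).

\bibitem{dre}
G.~Dimitroglou Rizell and J.~D. Evans, \emph{Exotic spheres and the topology of
symplectomorphism groups}, J. Topol. \textbf{8} (2015).

\bibitem{dww}
W.~Dwyer, M.~Weiss and B.~Williams, \emph{A parametrized index theorem for the
algebraic $K$-theory Euler class}, Acta Math. \textbf{190} (2003).

\bibitem{ees}
T.~Ekholm, J.~Etnyre and J.~Sabloff, \emph{A duality exact sequence for Legendrian
contact homology}, Duke Math. J. \textbf{150} (2009).

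\bibitem{eks}
T.~Ekholm, T.~Kragh and I.~Smith, \emph{Lagrangian exotic spheres}, J. Topol.
Anal. \textbf{8} (2016).

\bibitem{km}
M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math.
\textbf{77} (1963).

\bibitem{ks}
R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds,
smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

\bibitem{kragh}
T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture},
with an appendix by M.~Abouzaid, Geom. Topol. \textbf{17} (2013).

\bibitem{kk}
M.~Krannich and A.~Kupers, \emph{Pontryagin--Weiss classes and a rational
decomposition of spheres}, preprint, 2025.

\bibitem{quillen}
D.~Quillen, \emph{Letter from Quillen to Milnor on
$\mathrm{Im}(\pi_i O \to \pi_i^s \to K_i\Z)$}, Algebraic $K$-theory (Evanston,
1976), Lecture Notes in Math. 551, Springer, 1976.

\bibitem{seidel}
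P.~Seidel, \emph{Symplectic automorphisms of $T^*S^2$}, arXiv preprint, March
1998.

\bibitem{waldhausen}
F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, Current
trends in algebraic topology, Part 1, CMS Conf. Proc. 2, Amer. Math. Soc., 1982.

\bibitem{weiss}
M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom.
Topol. \textbf{25} (2021).

\end{thebibliography}

\end{document}
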